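\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}
\title[Failure of Runge approximation]{Failure of Runge approximation on a separable reflexive Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Runge approximation, entire function, polynomial, Banach space}

\begin{abstract}
We construct a separable reflexive complex Banach space $E$ with the following property. Whenever $0<r<1<R$, there is a holomorphic function $f$ on the unit ball of $E$ such that $f-g$ is unbounded on the ball of radius $r$ for every function $g$ holomorphic on the ball of radius $R$. In particular, $f$ cannot be uniformly approximated there by entire functions. This answers both forms of Lempert's Runge approximation problem in the negative for separable spaces.
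\end{abstract}
\maketitle

\section{Introduction and main results}

A holomorphic function on the unit ball of $\C^n$ is the uniform limit of its Taylor polynomials on every smaller ball. In an infinite dimensional Banach space $X$ polynomials cannot play this role, because a holomorphic function on the open unit ball $B_X$ may be unbounded on smaller balls. Entire functions, however, may also be unbounded on balls, and Lempert proposed to use them instead. The resulting problem has two forms; see the survey \cite{M2}.

Question one. Given $r\in(0,1)$, is every holomorphic function on $B_X$ a uniform limit on $rB_X$ of entire functions?

Question two. Is this true for at least one $r>0$, depending only on $X$?

These questions matter because Runge approximation allows one to pass from local to global solutions of the $\overline\partial$ equation. It is a basic ingredient of Lempert's vanishing theorem for sheaf cohomology \cite{L3}.

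Lempert obtained positive answers for $\ell_1$ \cite{L1} and for suitably normed spaces with a countable unconditional basis \cite{L2}; see also Josefson \cite{J}. Patyi \cite{P} treated $\ell_1$-sums of finite dimensional spaces, and Meylan \cite{M1} answered Question two for spaces with an unconditional finite dimensional decomposition. In the opposite direction, Lempert \cite{L4} showed that approximation fails in the nonseparable space $\ell_\infty$. As far as we know, both questions have remained open for the class of separable spaces. We answer them as follows.

\begin{theorem}\label{main}
There is a separable reflexive complex Banach space $E$ such that, for all $0<r<1<R$, there exists a holomorphic function $f:B_E\to\C$ with
\[
\sup_{rB_E}|f-g|=\infty\quad\text{for every holomorphic } g:RB_E\to\C .
\]
\end{theorem}

By dilating $f$, one sees that Question two has a negative answer for every equivalent norm on $E$. The space is built for this purpose, and we make no claim about classical spaces such as $C[0,1]$.

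Theorem \ref{main} will be deduced from a result on polynomials. It says that a polynomial which is close to $1$ on a certain fixed compact set cannot be too small on a subspace lying arbitrarily far out in the space.

\begin{theorem}\label{poly}
There are a separable Banach space $X$, a bounded symmetric bilinear form $q$ on $X$, a compact set $K\subset\overline{B}_X$, and finite dimensional subspaces $U_m\subset X_m\subset X$, $m\in\N$, such that:
\begin{enumerate}
\item $q(x,x)=1$ on $K$, and the operator $x\mapsto q(x,\cdot)$ from $X$ to $X^*$ is weakly compact.
\item The vectors which are $q$-orthogonal to all but finitely many $U_m$ are dense in $X$.
\item For every $2m$-homogeneous polynomial $\Psi$ on $X_m$ there is $x\in K\cap X_m$ with
\[
\re\Psi(x)\le 2e^m\|\Psi|_{U_m}\|+3m^{-m}\|\Psi\| .
\]
\end{enumerate}
\end{theorem}

Parts of our construction resemble the scheme by which Azagra, Fry and Keener \cite{AFK}, building on Kurzweil \cite{K}, approximate Lipschitz functions by real analytic ones. They replace cutoff functions by holomorphic ones with very small tails. They also cut a function into slices and glue approximations of the slices so that the error does not grow with their number. We use none of their theorems, but Lemmas \ref{cutoff} and \ref{kernel} play similar roles for kernels on an infinite torus. The function $f$ is also assembled like their sup-partitions of unity. Its $m$-th term is controlled near the first $m$ points of a dense sequence, on neighborhoods which depend neither on $m$ nor on the coefficients.

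Several ideas are borrowed. The kernel of Lemma \ref{kernel} has square zero and trace one, as in Grothendieck's formulation \cite{Gr} of the approximation problem solved by Enflo \cite{E}. Our analytic functions on the torus are a variant of Garling's Hardy martingales \cite{Ga}. Letting the past choose the order of the variables was suggested by Vershik's nonstandard filtrations \cite{V}. Enlarging a unit ball by random vectors in order to remove unwanted operators is Gluskin's method \cite{Gl}.

\section{A brief outline of the proof}

We first construct a kernel $h$ on a product $\Omega$ of circles. It is analytic, with mean zero, in each variable, and yet $h(\omega,\omega)=1$. We write $h(\omega,\omega')=q(M(\omega),M(\omega'))$, where $M$ has relatively compact range in a Banach space $Z$. The set $K$ will be the closure of this range.

When the coordinates of $\omega$ are revealed in order, $M$ becomes a martingale with two kinds of steps. The first kind are analytic in one variable and do not change the mean of any polynomial. The second kind are $2^k$ steps of size $2^{-k/2}$, where $k$ is as large as we please. These affect the mean of a polynomial essentially through their total conditional covariance $A_k(\omega)$, a tensor of trace one.

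We then attach a space $U_m=\C^n$ to $Z$ and add finitely many random vectors to the unit ball. The form $q$ stays bounded, while all the tensors $A_k(\omega)$ become close to $\frac1n\sum_l e_l\otimes e_l$. As a result, $M$ has almost the same moments of order $2m$ as a Gaussian vector in $U_m$. This gives Theorem \ref{poly}.

Finally, $f$ is a series whose coefficients are additional variables. If $f$ could be approximated, then $q(x,x)^m$ could be changed slightly on $K$ so as to become exponentially small on the unit ball of $U_m$. Theorem \ref{poly} forbids this.

\section{Notation and basic definitions}

All spaces are complex. The letter $C$ denotes absolute constants, which may change from line to line, and $C_d$ denotes constants depending only on $d$. Tensors in $X\widehat\otimes_\pi X$ carry the projective norm, and a bounded bilinear form $q$ acts on them by $q(x\otimes y)=q(x,y)$.

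Let $\mathrm{Pol}_d(X)$ be the space of continuous polynomials of degree at most $d$, with the supremum norm on $B_X$. The directional derivatives $\partial_x$ are commuting operators on this space. They satisfy $\|\partial_x\|\le C_d\|x\|$, any product of $d+1$ of them vanishes, and $e^{\partial_x}$ is translation by $x$. For $t=\sum x_i\otimes y_i\in X\widehat\otimes_\pi X$ we put $\cL_t=\frac12\sum\partial_{x_i}\partial_{y_i}$, so that $\|\cL_t\|\le C_d\|t\|$.

Let $T$ be the set of finite words $v$ in the letters $0,1$ with length $|v|\ge4$. We denote by $T_v$ the set of words extending $v$, including $v$ itself. We denote by $L_v$ the set of words in $T$ to the left of $v$: those which have a $0$, while $v$ has a $1$, at the first place where the two differ. Write $u\prec v$ if $u\in L_v\cup T_v$ and $u\ne v$. This is a total order, and the children $v0,v1$ come before $v$.

Fix an integer $b$ with $\sqrt{b!}\ge 2\cdot12^{4b}$. Let
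\[
\Omega=\prod_{v\in T}(\T^b)^{2^{|v|}},
\]
with its Haar probability $\mu$. We write $\omega=(\xi_v)$ and $\omega'=(\xi'_v)$, and regard $\xi_v$ as an array of $2^{|v|}$ rows with $b$ entries each.

Let $\mu^-_{v,\omega}$ be the product measure which freezes the coordinates of $\omega$ indexed by $L_v$ and is Haar measure on the others. Define $\mu^+_{v,\omega}$ in the same way with $L_v\cup T_v$. For every $\omega$, put
\[
\E_v^\pm F(\omega)=\int F\,d\mu^\pm_{v,\omega},\qquad \Delta_v=\E_v^+-\E_v^-,\qquad
A_k(F)=\sum_{|v|=k}\E_v^-(\Delta_vF\otimes\Delta_vF).
\]
Finally, set $\tau_k=(2/3)^{2^{k-1}}$. Then $\tau_k\le2^{-k}$ for $k\ge4$, and $\tau_k$ tends to zero faster than any geometric sequence.

\section{Preliminary results: analytic functions on $\Omega$ and their moments}

\subsection{Three classical tools}
We shall use the following facts.
\begin{enumerate}
\item[(A)] If $Y_1,\dots,Y_N$ are polynomials of degree at most $2$ in independent random signs, then $\E\max_i|Y_i|\le C\log(2N)\max_i\|Y_i\|_2$. This follows from Bonami's inequality $\|Y\|_p\le Cp\|Y\|_2$ \cite{B}, with $p=2+\log N$.
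\item[(B)] A bounded set $H\subset\ell_\infty(\Gamma)$ is relatively weakly compact provided that $\lim_i\lim_j\varphi_i(\gamma_j)=\lim_j\lim_i\varphi_i(\gamma_j)$ whenever $\varphi_i\in H$, $\gamma_j\in\Gamma$ and both limits exist \cite{Gr0}.
\item[(C)] Every weakly compact operator factors through a reflexive space \cite{DFJP}.
\end{enumerate}

\subsection{The order in which the variables are read}
Cut $\T$ into $12$ equal half-open arcs. The \emph{label} of $\xi_v$ records the arc containing each of its entries.

Let $|v|=k$ and $G=2^k$. The pair $(\xi_{v0},\xi_{v1})$ has $12^{4bG}$ possible labels. Consider lists of $G$ linear orders on $\{1,\dots,b\}$. There are $(b!)^G$ lists, and at most $2^G(b!)^{G/2}$ of them differ from a given one in fewer than $G/2$ places. A greedy choice therefore gives at least $(\sqrt{b!}/2)^G\ge12^{4bG}$ lists, any two of which differ in at least $G/2$ places. We assign distinct lists from this family to the distinct labels of $(\xi_{v0},\xi_{v1})$.

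Now read $\xi_v$ row by row, using in the $i$-th row the $i$-th order of the assigned list. Call the successive entries $\theta_{v,1},\dots,\theta_{v,bG}$. Let $\mathcal F_{v,p}$ be the $\sigma$-algebra generated by the $\xi_u$ with $u\prec v$ and by $\theta_{v,1},\dots,\theta_{v,p}$. These $\sigma$-algebras form a chain. Since the reading order is $\mathcal F_{v,0}$-measurable, $\theta_{v,p}$ is uniformly distributed and independent of $\mathcal F_{v,p-1}$.

\begin{definition}
A \emph{monomial at $v$} is a function $a\,\theta_{v,p}^n$, where $n\ge1$ and $a$ is a bounded $\mathcal F_{v,p-1}$-measurable scalar function. A bounded strongly measurable $F:\Omega\to X$ is \emph{analytic} if $\int F\,d\mu=0$ and $\int\varphi F\,d\mu=0$ for every monomial $\varphi$.
\end{definition}

A monomial at $v$ has integral zero with respect to $\xi_v$. A product of two monomials is again a monomial, in the later of the two variables. Hence monomials are analytic.

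\subsection{A Gaussian formula for moments}
The next proof uses the exponential martingale familiar from the martingale central limit theorem.

\begin{lemma}\label{wick}
Let $M:\Omega\to\overline B_X$ be analytic and a uniform limit of simple Borel functions. Let $k\ge5$, and suppose that $\|\Delta_vM\|\le3\cdot2^{-k/2}$ for $|v|=k$. If $t$ is a tensor with $\|A_k(M)(\omega)-t\|\le\eta\le1$ for all $\omega$, then
\[
\Big|\int\Psi(M)\,d\mu-(e^{\cL_t}\Psi)(0)\Big|\le C_d(\eta+2^{-k/2})\|\Psi\|
\quad\text{for all }\Psi\in\mathrm{Pol}_d(X).
\]
\end{lemma}

\begin{proof}
The ordered set $T$ splits into finitely many intervals: the sets $T_v$ with $|v|=k$, and the singletons $\{u\}$ with $|u|<k$. Reveal them in order, each $T_v$ in one step and each $\xi_u$ one variable $\theta_{u,p}$ at a time. The conditional expectations of $M$ form a finite martingale $(M_s)$ from $0$ to $M$.

Let $\delta$ be its increment at a step $\theta=\theta_{u,p}$. Analyticity gives $\E(\theta^n\delta\mid\mathcal F_{u,p-1})=0$ for all $n\ge0$. So, for almost every past, the Fej\'er means of $\theta\mapsto\partial_\delta$ are polynomials in $\theta$ without constant term. They are uniformly bounded and converge in $L_1$. Thus all positive powers of $\partial_\delta$ have conditional mean zero, and $\E(e^{\partial_\delta}\mid\mathcal F_{u,p-1})=I$.

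At the step $T_v$ the increment is $\Delta_vM$. Put $B_v=\E_v^-\exp(\partial_{\Delta_vM})$ and $t_v=\E_v^-(\Delta_vM\otimes\Delta_vM)$. Since $\E_v^-\Delta_vM=0$, we have
\[
B_v=I+\cL_{t_v}+O(2^{-3k/2})=\exp\big(\cL_{t_v}+O(2^{-3k/2})\big).
\]
Here all operators commute, exponentials and logarithms are finite sums, and the implied constants depend only on $d$.

It follows that $e^{\partial_{M_s}}\prod B_v^{-1}$ is a martingale, the product being taken over the sets $T_v$ already revealed. Therefore $\int e^{\partial_M}\prod_{|v|=k}B_v^{-1}\,d\mu=I$. Since $\|A_k(M)\|\le9$,
\[
\prod_{|v|=k}B_v^{-1}=\exp\big(-\cL_{A_k(M)}+O(2^{-k/2})\big)=e^{-\cL_t}+O(\eta+2^{-k/2}).
\]
Hence $\int e^{\partial_M}d\mu=e^{\cL_t}+O(\eta+2^{-k/2})$. Apply this to $\Psi$ and evaluate at $0$.
\end{proof}

\section{The proof of Theorem \ref{poly}}

For $v\in T$, let $s_v(\omega,\omega')$ be $1$ if $\xi_v$ and $\xi'_v$ have the same label, and $0$ otherwise.

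\subsection{Analytic cutoff functions}
The functions below have mean $1$ and modulus hardly more than $1$. They are small when two points have the same label at $v$ but different labels at a child of $v$.

\begin{lemma}\label{cutoff}
For $|v|=k$ there is a symmetric Borel function $\psi_v$ on $\Omega\times\Omega$, depending only on the coordinates $v,v0,v1$, such that:
\begin{enumerate}
\item $|\psi_v|\le e^{\tau_k}$. If $s_{v0}s_{v1}=1$ then $\psi_v=1$. If $s_{v0}s_{v1}=0$ and $s_v=1$ then $|\psi_v|\le1/2$.
\item For each $\omega'$, the function $1-\psi_v(\cdot,\omega')$ is a uniformly convergent series of monomials at $v$, and $\int|1-\psi_v|^2d\xi_v\le3\tau_k$.
\item When the labels are fixed, $\psi_v$ is a $C^{2^k}$-Lipschitz function of the entries, for the maximum metric.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1\le i\le G=2^k$. If $\omega$ and $\omega'$ read the $i$-th row at $v$ in the same order, put $\chi_i=0$. Otherwise take the first pair $\{\alpha,\beta\}$, in a fixed enumeration of pairs, on which the two orders disagree. Name it so that $\omega$ reads $\alpha$ before $\beta$. Denoting the two rows by $z$ and $z'$, put
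\[
\chi_i=\overline{z_\alpha}\,z_\beta\;\overline{z'_\beta}\,z'_\alpha .
\]
This is symmetric in $\omega,\omega'$. Define $\Pi_0=1$, $F_0=0$, and
\[
\Pi_i=\prod_{l\le i}(1+\re\chi_l),\qquad F_i=\sum_{l\le i}\Pi_{l-1}\chi_l,\qquad \psi_v=e^{-\tau_kF_G}.
\]
Then $\re F_G=\Pi_G-1\ge-1$, so $|\psi_v|\le e^{\tau_k}$. If $s_{v0}s_{v1}=1$, all the $\chi_i$ vanish. If $s_{v0}s_{v1}=0$, at least $G/2$ of them are nonzero. If in addition $s_v=1$, each nonzero $\chi_i$ has argument in $[-\pi/3,\pi/3]$. In that case $\Pi_G\ge(3/2)^{G/2}=1/\tau_k$, and $|\psi_v|\le e^{\tau_k-1}\le1/2$. This proves (1).

For (2), write
\[
\psi_v-1=\sum_{i=1}^G\sum_{n\ge1}e^{-\tau_kF_{i-1}}\frac{(-\tau_k\Pi_{i-1})^n}{n!}\,\chi_i^n .
\]
Fix $\omega'$, and split each term according to the labels of $\xi_{v0}$ and $\xi_{v1}$. Each nonzero piece is $z_\beta^n$ times a function of variables read before $z_\beta$, so it is a monomial at $v$. In particular $\int\psi_v\,d\xi_v=1$, and therefore $\int|1-\psi_v|^2d\xi_v\le e^{2\tau_k}-1\le3\tau_k$.

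Finally, with the labels fixed each $\chi_i$ is $4$-Lipschitz, so $F_G$ is $4G^22^G$-Lipschitz. Since the exponential is $e$-Lipschitz on $\{\re z\le1\}$, we obtain (3).
\end{proof}

\subsection{Slicing and gluing: the kernel}
Given a partition $\cP_j$ of $\Omega$, we write $\omega\sim_j\omega'$ if the two points lie in the same cell.

\begin{lemma}\label{kernel}
There are a bounded symmetric Borel function $h$ on $\Omega\times\Omega$ and partitions $\cP_j$, $j\ge4$, with the following properties. The partition $\cP_j$ is obtained by cutting into equal arcs every circle belonging to a word of length at most $j$, and $\log\#\cP_j\le C8^j$. Moreover, for all $j,k\ge4$:
\begin{enumerate}
\item $h(\omega,\omega)=1$, and $h(\cdot,\omega')$ is analytic for each $\omega'$.
\item $|h(\omega,\omega')-h(\omega,\omega'')|\le C2^{-j}$ if $\omega'\sim_j\omega''$.
\item At every point of $\Omega$,
\begin{align*}
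\sum_{|v|=k}\E_v^-|\Delta_vh(\cdot,\omega')|^2&\le C\tau_k&&\text{for all }\omega',\\
\sum_{|v|=k}\E_v^-\big|\Delta_v\big(h(\cdot,\omega')-h(\cdot,\omega'')\big)\big|^2&\le C\tau_j&&\text{if }\omega'\sim_j\omega''.
\end{align*}
\item The numbers $\gamma_v=\iint h\,d\mu^+_{v,\omega}d\mu^+_{v,\omega}-\iint h\,d\mu^-_{v,\omega}d\mu^-_{v,\omega}$ do not depend on $\omega$, and $\sum_{|v|=k}\gamma_v=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define functions $c_v$ on $\Omega\times\Omega$ with $|c_v|\le2^{-|v|}$, and put $S_k=\sum_{|v|=k}c_vs_v$. Thus $S_k$ is a sum of $2^k$ slices of height at most $2^{-k}$. We want to replace $S_k$ by $S_{k+1}$ plus an analytic function, with an error comparable to a single slice.

Set $c_v=1/16$ for $|v|=4$. Suppose the $c_v$ with $|v|=k$ are given. Let $\rho_k$ be the nearest point retraction of $\C$ onto $\{|z|\le2^{-k}\}$. Run through the words of length $k$ from left to right. Let $D_v^-$ be $0$ for the first word, and otherwise the function $D^+$ of the preceding word. Define
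\begin{align*}
c_{v0}=c_{v1}&=\tfrac12\rho_k(D_v^-),& D_v^0&=D_v^--c_{v0}s_{v0}-c_{v1}s_{v1},\\
D_v^+&=\psi_vD_v^0+c_vs_v,& \phi_v&=(1-\psi_v)D_v^0 .
\end{align*}
Let $D_k$ be the function $D^+$ of the last word. Adding the differences $D_v^+-D_v^-$, we get
\begin{equation}\label{tele}
S_k=S_{k+1}+\sum_{|v|=k}\phi_v+D_k .
\end{equation}
All these functions are symmetric. By induction, $c_v$ and $D_v^-$ depend only on coordinates indexed by $L_v$. Hence $D_v^0$ depends only on coordinates preceding $v$.

We claim that
\begin{equation}\label{debt}
|D_v^-|,\ |D_v^0|,\ |D_v^+|\le6\cdot2^{-k}\quad\text{for }|v|=k.
\end{equation}
Clearly $|D_v^0|\le|D_v^-|$. Put $d^\pm=2^k|D_v^\pm|$. By Lemma \ref{cutoff}(1),
\[
d^+\le\begin{cases}
e^{\tau_k}d^-&\text{if }s_v=0,\\
\max\{d^--1,0\}+1&\text{if }s_v=1,\ s_{v0}s_{v1}=1,\\
d^-/2+1&\text{if }s_v=1,\ s_{v0}s_{v1}=0.
\end{cases}
\]
In each case $\max\{d^+,2\}\le e^{\tau_k}\max\{d^-,2\}$. There are $2^k$ steps and $2^k\tau_k\le1$, so $d^\pm\le2e<6$. This proves the claim.

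Define $h_0=S_4-\sum_{k\ge4}D_k$. By \eqref{tele} and \eqref{debt}, uniformly on $\Omega\times\Omega$,
\begin{equation}\label{expand}
h_0=\sum_{|u|<n}\phi_u+S_n+O(2^{-n}).
\end{equation}
On the diagonal, all $s_v$ and $\psi_v$ equal $1$. Hence $c_v$ and $h_0$ take constant values $c_v^*$ and $\gamma$ there, and $\gamma=\lim_n\sum_{|u|=n}c_u^*$. Also $|\gamma-1|\le\sum_{k\ge4}6\cdot2^{-k}=3/4$. We put $h=h_0/\gamma$.

Let us check (1). By Lemma \ref{cutoff}(2), $\phi_u(\cdot,\omega')$ is a uniformly convergent series of monomials at $u$. For $|u|=n$, with all other variables fixed,
\begin{equation}\label{small}
\int\phi_u\,d\xi_u=0,\qquad \int|\phi_u|^2d\xi_u\le C4^{-n}\tau_n,\qquad
\int|c_us_u|^2d\xi_u\le4^{-n}12^{-b2^n}.
\end{equation}
Thus $S_n(\cdot,\omega')\to0$ in $L_2(\mu)$. By \eqref{expand}, $h(\cdot,\omega')$ is an $L_2$ limit of analytic functions, so it is analytic.

Next we choose $\cP_j$. The functions $\phi_u$ with $|u|<j$ and $D_k$ with $k<j$ involve only words of length at most $j$. Fix the labels of both points at these words. The $\psi_u$ involved are then $C^{2^j}$-Lipschitz. Each of the fewer than $2^j$ steps of the recursion multiplies the largest Lipschitz constant present by at most $7$. So all these functions are $C^{2^j}$-Lipschitz, with a larger $C$.

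Subdivide each of the $12$ arcs into $N_0^{2^j}$ equal arcs, where $N_0$ is a large absolute integer, and let $\cP_j$ be the resulting partition. Then the functions above oscillate by at most $\tau_j$ on every product of two cells. At most $C4^j$ circles are cut, so $\log\#\cP_j\le C8^j$. On a product of two cells $S_4$ is constant, and $h_0$ oscillates by at most $j\tau_j+24\cdot2^{-j}\le C2^{-j}$. This gives (2).

For (3), fix $\omega'$ and apply $\Delta_v$ to \eqref{expand}. This operator fixes $\phi_u$ for $u\in T_v$ and annihilates every other $\phi_u$. It also annihilates the terms of $S_n$ with $u\in L_v$. By \eqref{small}, the sum of the remaining terms of $S_n$ tends to zero in $L_2(\mu^-_{v,\omega})$. Therefore, for every $\omega$,
\[
\Delta_vh_0(\cdot,\omega')=\sum_{u\in T_v}\phi_u(\cdot,\omega')\quad\text{in }L_2(\mu^-_{v,\omega}).
\]
Terms belonging to different words are orthogonal, as one sees by integrating in the later coordinate. Hence the first sum in (3) is at most $C\sum_{n\ge k}2^n4^{-n}\tau_n\le C\tau_k$. In the second sum, the words of length at least $j$ contribute at most $C\tau_j$ for the same reason. The shorter words contribute at most $C2^j\tau_j^2\le C\tau_j$.

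Finally, let $I$ be $L_v$ or $L_v\cup T_v$. Integrate \eqref{expand} in both variables against $\mu^-_{v,\omega}$ or $\mu^+_{v,\omega}$, respectively. The two points then coincide on $I$, so $\phi_u=0$ and $c_us_u=c_u^*$ for $u\in I$. By \eqref{small}, the $\phi_u$ with $u\notin I$ have integral zero, and the contribution of the remaining terms of $S_n$ tends to zero. The double integral of $h_0$ is thus $\lim_n\sum_{u\in I,\,|u|=n}c_u^*$. Consequently
\[
\gamma_v=\gamma^{-1}\lim_n\sum_{u\in T_v,\,|u|=n}c_u^*,
\]
and (4) follows.
\end{proof}

\subsection{The space generated by the kernel}
Let $\Gamma$ consist of the Dirac measures $\delta_\omega$ and the measures $2^{j/2}(\delta_\omega-\delta_{\omega'})$ with $j\ge4$ and $\omega\sim_j\omega'$. By Lemma \ref{kernel}(2), the pairing $\iint h\,d\nu\,d\nu'$ is bounded on $\Gamma\times\Gamma$. Indeed, for two differences with indices $i\le j$ it is at most $C2^{(i+j)/2}2^{-j}$. It therefore defines a bounded symmetric bilinear form on $\ell_1(\Gamma)$.

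Let $Z$ be the quotient of $\ell_1(\Gamma)$ by the null space of this form, and let $q$ be the induced nondegenerate form on $Z$. Let $M(\omega)\in Z$ be the class of $\delta_\omega$. Then
\[
q(M(\omega),M(\omega'))=h(\omega,\omega').
\]
The ball $\overline B_Z$ is the closed absolutely convex hull of $M(\Omega)$ and the sets
\[
\mathcal D_j=\{2^{j/2}(M(\omega)-M(\omega')):\omega\sim_j\omega'\},\qquad j\ge4 .
\]
In particular, $M$ oscillates by at most $2^{-j/2}$ on each cell of $\cP_j$. So $M$ is a uniform limit of simple Borel functions, its range is relatively compact, and $Z$ is separable. The functionals $q(\cdot,M(\omega'))$ separate the points of $Z$, so $M$ is analytic by Lemma \ref{kernel}(1).

For $|v|=k\ge5$, the operator $\Delta_v$ annihilates functions which are constant on the cells of $\cP_{k-1}$. Hence
\begin{equation}\label{incr}
\|\Delta_vM\|\le2\cdot2^{-(k-1)/2}\le3\cdot2^{-k/2}.
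\end{equation}
Moreover, $\gamma_v=2q(\E_v^-M,\Delta_vM)+q(\Delta_vM,\Delta_vM)$. Applying $\E_v^-$ and summing over $|v|=k$, we obtain
\begin{equation}\label{trace}
q\big(A_k(M)(\omega)\big)=1\quad\text{for all }\omega .
\end{equation}

\subsection{Making the covariance independent of the path}
Extend $q$ to $Z\oplus\C^n$ by making the summands orthogonal and setting $q(x,y)=\sum_l x_ly_l$ on $\C^n$. Let $t_n=\frac1n\sum_{l=1}^ne_l\otimes e_l$. Let $\cS_{m,n}$ be the set of vectors in $\C^n$ with Euclidean norm at most $1$ and at most $m$ nonzero coordinates.

\begin{lemma}\label{random}
Let $m\in\N$ and $\varepsilon>0$. For all large $k$, with $n=\lceil1/\tau_k\rceil$, there is a finite set $\cR\subset Z\oplus\C^n$ such that:
\begin{enumerate}
\item $|q(u,x)|\le\varepsilon$ for all $u\in\cR$ and $x\in\cR\cup\cS_{m,n}\cup\overline B_Z$.
\item For every $\omega$, the tensor $A_k(M)(\omega)-t_n$ lies within $\varepsilon$ of the convex hull of $\{u\otimes u:u\in\cR\}$, in the projective norm over $Z\oplus_1\ell_1^n$.
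\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline M$ be obtained by averaging $M$ over the cells of $\cP_{2k}$. Since the cells are product sets, this averaging commutes with the operators $\E_v^\pm$. Thus $\overline M$ satisfies \eqref{incr}. As $\|M-\overline M\|\le2^{-k}$, it follows that
\begin{equation}\label{bar}
\|A_k(M)-A_k(\overline M)\|\le12\cdot2^{-k/2}.
\end{equation}

On a cell $P\in\cP_{2k}$, the tensor $A_k(\overline M)$ has a constant value $\sum_ia_i^P\otimes a_i^P$. Here $i=(v,Q)$ runs through the pairs with $|v|=k$ and $Q\in\cP_{2k}$, and
\[
a_{(v,Q)}^P=\mu^-_{v,\omega}(Q)^{1/2}\,(\Delta_v\overline M)|_Q\qquad(\omega\in P).
\]
The number $D$ of these indices satisfies $\log D\le C64^k$. Lemma \ref{kernel}(3) and Jensen's inequality give
\begin{align}
\sum_i|q(a_i^P,M(\omega'))|^2&\le C\tau_k&&\text{for all }\omega',\label{l2a}\\
\sum_i|q(a_i^P,M(\omega')-M(\omega''))|^2&\le C\tau_j&&\text{if }\omega'\sim_j\omega''.\label{l2b}
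\end{align}
Each value of $\Delta_v\overline M$ is a difference of two averages of values of $M$, and the weights $\mu^-_{v,\omega}(Q)$ add up to $2^k$. So \eqref{l2a} and Minkowski's inequality yield
\begin{equation}\label{hs}
\sum_{i,i'}|q(a_i^P,a_{i'}^{P'})|^2\le C2^k\tau_k\quad\text{for all cells }P,P'.
\end{equation}

Choose $\sigma_P\in\C$ with $\sigma_P^2=-\sum_iq(a_i^P,a_i^P)$. By \eqref{trace} and \eqref{bar}, $\sigma_P^2=-1+O(2^{-k/2})$. Enlarge the family $(a_i^P)_i$ by the $n$ vectors $\sigma_Pn^{-1/2}e_l$. The enlarged families still satisfy \eqref{l2a}, \eqref{l2b} and, since $1/n\le\tau_k$, also \eqref{hs}. Their members have norm at most $1$ for large $k$, and
\begin{equation}\label{zero}
\sum_iq(a_i^P,a_i^P)=0,\qquad
\Big\|A_k(M)-t_n-\sum_ia_i^P\otimes a_i^P\Big\|\le C2^{-k/2}\ \text{ on }P .
\end{equation}

For each $P$ take $N=(D+n)^8$ vectors $u^P_1,\dots,u^P_N$ of the form $\sum_i\pm a_i^P$, with all signs independent and uniform. Let $\cR$ consist of all these vectors. The logarithm of their number is at most $C64^k$. We show that the quantities to be controlled have expectations tending to zero as $k\to\infty$. This is enough, since their sum is then small for some choice of signs.

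First, an average of $N$ independent signs has $L_2$ norm $N^{-1/2}$. Expanding the tensors, we find
\[
\E\sum_P\Big\|\frac1N\sum_{l=1}^Nu_l^P\otimes u_l^P-\sum_ia_i^P\otimes a_i^P\Big\|
\le\frac{D(D+n)^2}{\sqrt N}\le\frac1{D+n}.
\]
Together with \eqref{zero}, this takes care of (2).

Second, for $u,u'\in\cR$ the number $q(u,u')$ is a polynomial of degree $2$ in the signs. It has no constant term, even when $u=u'$, because of \eqref{zero}. By \eqref{hs} its $L_2$ norm is at most $C(2^k\tau_k)^{1/2}$. So (A) gives
\[
\E\max_{u,u'}|q(u,u')|\le C64^k(2^k\tau_k)^{1/2}\to0 .
\]

Third, $|q(u,x)|\le C\sqrt{m/n}\to0$ for $u\in\cR$ and $x\in\cS_{m,n}$.

It remains to deal with $\overline B_Z$. Put $\widehat u(\omega')=q(u,M(\omega'))$. For large $k$ and all $j\ge7k$ we have $D\le\tau_j^{-1/2}$. By \eqref{l2b} and the Cauchy--Schwarz inequality, $\widehat u$ then oscillates by at most $C\tau_j^{1/4}$ on each cell of $\cP_j$. Apply (A) and \eqref{l2a} at one point of each cell of $\cP_{7k}$. This gives
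\[
\E\max_u\|\widehat u\|_\infty\le C8^{7k}\tau_k^{1/2}+C\tau_{7k}^{1/4}.
\]
By the description of $\overline B_Z$,
\[
\sup_{x\in\overline B_Z}|q(u,x)|\le2\cdot2^{7k/2}\|\widehat u\|_\infty+C\sup_{j\ge7k}2^{j/2}\tau_j^{1/4}.
\]
The expectation of the maximum over $u$ of the right side tends to zero.
\end{proof}

\subsection{The space $X$}
We choose inductively $\varepsilon_m\in(0,\frac1{2m})$ and then $k_m\ge5$. Lemma \ref{random}, applied with $m$ and $\varepsilon_m$, provides $n_m$ and $\cR_m$. Let $U_m$ be a copy of $\C^{n_m}$, and put
\[
\cG_m=\cS_{m,n_m}\cup\varepsilon_m^{-1/2}\cR_m\subset Z\oplus U_m .
\]
We take $\varepsilon_m$ so small and $k_m$ so large that:
\begin{enumerate}
\item[(i)] $C_{2m}(2\varepsilon_m+2^{-k_m/2})\le m^{-m}$, where $C_{2m}$ is the constant of Lemma \ref{wick};
\item[(ii)] $n_m\ge m^{m+2}$;
\item[(iii)] $\sqrt{\varepsilon_m}\,\|z\|_Z\le1$ whenever $z$ is the $Z$-component of a vector in $\cG_1\cup\dots\cup\cG_{m-1}$.
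\end{enumerate}

Extend $q$ to the algebraic sum $Z\oplus U_1\oplus U_2\oplus\cdots$ by making the summands orthogonal. By Lemma \ref{random}(1) and (iii), $q$ is bounded on pairs of vectors from $\overline B_Z\cup\bigcup_m\cG_m$. Since $q$ is nondegenerate, the gauge of the absolutely convex hull of this set is a norm. Let $X$ be the completion.

Then $X$ is separable, $q$ is bounded on $X$, and each inclusion $Z\oplus_1\ell_1^{n_m}\to X$ is a contraction. Let $K$ be the closure of $M(\Omega)$ in $X$. It is compact, and $q(x,x)=1$ on it. Property (2) of Theorem \ref{poly} is clear.

Let us check weak compactness. Let $\cG$ be the union of the relatively compact sets $M(\Omega)$, $\mathcal D_j$ and $\cG_m$. Its closed absolutely convex hull is $\overline B_X$, so $X^*$ embeds isometrically in $\ell_\infty(\cG)$. For every $x\in X$,
\[
\lim_j\sup_{\mathcal D_j}|q(x,\cdot)|=0,\qquad\lim_m\sup_{\cG_m}|q(x,\cdot)|=0 .
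\]
Indeed, for $x$ in $M(\Omega)$ or in some $U_l$ this follows from Lemmas \ref{kernel}(2) and \ref{random}(1), and such vectors span a dense subspace.

Hence every sequence in $\cG$ has a subsequence $(x_i)$ which either converges in norm or satisfies $q(x_i,\cdot)\to0$ pointwise. For two such sequences, the iterated limits of $q(x_i,x'_j)$ agree. This is immediate if one of them converges in norm, and otherwise both limits are $0$. By (B), the set $\{q(x,\cdot):x\in\cG\}$ is relatively weakly compact. By Krein's theorem so is its absolutely convex hull. This completes the proof of (1).

We turn to (3). Fix $m$, and write $n=n_m$ and $k=k_m$. The vectors of $\cR_m$ have norm at most $\sqrt{\varepsilon_m}$ in $X$. So Lemma \ref{random}(2) gives
\[
\|A_k(M)(\omega)-t_n\|_{X\widehat\otimes_\pi X}\le2\varepsilon_m\quad\text{for all }\omega .
\]
Let $\Psi$ be a continuous $2m$-homogeneous polynomial on $X$. Then
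\[
(e^{\cL_{t_n}}\Psi)(0)=\frac1{m!\,n^m}\sum_{l_1,\dots,l_m=1}^n2^{-m}\,\partial_{e_{l_1}}^2\cdots\partial_{e_{l_m}}^2\Psi .
\]
Each summand is the coefficient of $\zeta_1^2\cdots\zeta_m^2$ in $\Psi(\sum_i\zeta_ie_{l_i})$. For $\zeta\in\T^m$, the vector $\sum_i\zeta_ie_{l_i}$ has norm at most $m$. If the $l_i$ are distinct, it has norm at most $\sqrt m$, because $\cS_{m,n}\subset\overline B_X$. By (ii), the proportion of tuples with a repetition is at most $m^2/n\le m^{-m}$. Cauchy's estimates therefore give
\[
|(e^{\cL_{t_n}}\Psi)(0)|\le\frac{2m^m}{m!}\|\Psi|_{U_m}\|\le2e^m\|\Psi|_{U_m}\| .
\]
By Lemma \ref{wick}, \eqref{incr} and (i), we conclude that
\begin{equation}\label{key}
\Big|\int\Psi(M)\,d\mu\Big|\le2e^m\|\Psi|_{U_m}\|+m^{-m}\|\Psi\| .
\end{equation}

It remains to pass to a finite dimensional subspace. The $2m$-homogeneous polynomials of norm at most one are equi-Lipschitz on $\overline B_X$. So there is a finitely supported probability $\nu$ on $K$ such that
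\[
\Big|\int\Psi\,d\nu-\int\Psi(M)\,d\mu\Big|\le m^{-m}\|\Psi\|
\]
for all $2m$-homogeneous $\Psi$ on $X$.

Consider the finite dimensional subspaces $F\subset X$ containing $U_m$ and the support of $\nu$. Suppose that none of them can serve as $X_m$. Then each $F$ carries a $2m$-homogeneous polynomial $\Psi_F$ of norm one with
\[
\re\int\Psi_F\,d\nu\ge2e^m\|\Psi_F|_{U_m}\|+3m^{-m}.
\]
Take the pointwise limit along an ultrafilter refining the order filter of these subspaces. It is a $2m$-homogeneous polynomial $\Psi$ on $X$ with $\|\Psi\|\le1$. The convergence is uniform on $B_{U_m}$, since $U_m$ is finite dimensional, so $\Psi$ satisfies the same inequality. This contradicts \eqref{key} and the choice of $\nu$. The proof of Theorem \ref{poly} is complete. \qed

\section{Proof of Theorem \ref{main}}

\subsection{The space $E$ and the functions $f_s$}
We keep the notation of Theorem \ref{poly}. By (C), there are a reflexive space $W$, operators $J:X\to W$ and $J':X\to W^*$, and a number $\kappa\ge1$ such that
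\[
q(x,x')=(J'x')(Jx),\qquad\|J\|\le1,\qquad\|J'\|\le\kappa .
\]
Replacing $W$ by the closure of $JX$, we may assume that $J$ has dense range. Then $W$ is separable.

By Theorem \ref{poly}(2), there is a dense sequence $w_i=Jx_i$ in $B_W$ in which each $x_i$ is orthogonal to all but finitely many $U_m$. After inserting enough zeros into the sequence, we have
\begin{equation}\label{orth}
(J'x)(w_i)=0\quad\text{for }x\in U_m,\ i\le m .
\end{equation}

For $m,s\in\N$, let $Y_{m,s}$ be the finite dimensional space of polynomials on $W$ spanned by the powers $y_x=(J'x)^m$ with $x\in X_m$. We give it the norm
\[
\|y\|=\sup\{|y(w)|:\ \|w-w_i\|<1/s\text{ for some }i\le m\}.
\]
The balls involved lie in $2B_W$. Using \eqref{orth} as well, we get
\begin{equation}\label{ynorm}
\|y_x\|\le(2\kappa\|x\|)^m\ \text{ for }x\in X_m,\qquad
\|y_x\|\le(\kappa\|x\|/s)^m\ \text{ for }x\in U_m .
\end{equation}

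Let $Y$ be the $\ell_2$-sum of all the spaces $Y_{m,s}$, and let $E=W\oplus_\infty Y$. This space is separable and reflexive. For $s\in\N$ define
\[
f_s(w,y)=\sum_{m=1}^\infty2^{-m}y_{m,s}(w),\qquad(w,y)\in B_E .
\]
Each term is a continuous polynomial on $E$. If $\|w-w_i\|<1/s$ and $\|y\|<1$, the $m$-th term is bounded by $2^{-m}$ for all $m\ge i$. These open sets cover $B_E$, so $f_s$ is holomorphic.

\subsection{The case $R=9\kappa$}
Given $r\in(0,1)$, fix an integer $s>2e\kappa/r$. Suppose that $g$ is holomorphic on $9\kappa B_E$ and that $|f_s-g|\le\Lambda<\infty$ on $rB_E$.

Let $g_m(w,y)$ be the part of the Taylor series of $g$ at $0$ which is $m$-homogeneous in $w$ and linear in $y$. Cauchy's estimates for $f_s-g$ give
\[
|2^{-m}y(w)-g_m(w,y)|\le\Lambda r^{-m-1}\|w\|^m\|y\|\quad\text{for }w\in W,\ y\in Y_{m,s}.
\]
Regard $y_x$ as an element of $Y_{m,s}$, and define a $2m$-homogeneous polynomial on $X_m$ by
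\[
\Psi_m(x)=q(x,x)^m-2^mg_m(Jx,y_x).
\]
Since $y_x(Jx)=q(x,x)^m$, the last estimate and \eqref{ynorm} show that
\[
\|\Psi_m\|\le\frac\Lambda r\Big(\frac{4\kappa}r\Big)^m,\qquad
\|\Psi_m|_{U_m}\|\le\frac\Lambda r\Big(\frac{2\kappa}{rs}\Big)^m .
\]
By the choice of $s$,
\begin{equation}\label{tozero}
2e^m\|\Psi_m|_{U_m}\|+3m^{-m}\|\Psi_m\|\to0 .
\end{equation}

On the other hand, $\{(\zeta Jx,0):x\in K,\ |\zeta|\le8\kappa\}$ is a compact subset of the domain of $g$. So there are $\eta>0$ and $\Lambda'<\infty$ such that $|g(\zeta Jx,y)|\le\Lambda'$ whenever $x\in K$, $|\zeta|\le8\kappa$ and $\|y\|\le\eta$. For $x\in K\cap X_m$, Cauchy's estimates now give
\[
|\Psi_m(x)-1|=2^m|g_m(Jx,y_x)|\le2^m\,\frac{\Lambda'}{\eta}\,(8\kappa)^{-m}(2\kappa)^m=\frac{\Lambda'}{\eta}\,2^{-m}.
\]
For large $m$, this and \eqref{tozero} contradict Theorem \ref{poly}(3). Hence $f_s-g$ is unbounded on $rB_E$.

\subsection{The case of an arbitrary $R>1$}
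Suppose that the theorem fails for some $0<r<1<R$. Then every holomorphic function on $B_E$ is at bounded distance, on $rB_E$, from a holomorphic function on $RB_E$. By dilation, every holomorphic function on $R^nB_E$ is at bounded distance, on $rR^nB_E\supset rB_E$, from a holomorphic function on $R^{n+1}B_E$.

Start from $f_s$ with $s>2e\kappa/r$, and repeat this step until $R^n\ge9\kappa$. We obtain a holomorphic function on $9\kappa B_E$ at bounded distance from $f_s$ on $rB_E$, which we have just shown to be impossible. \qed

\end{document}
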